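\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ov}{\overline}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\Si}{\Sigma}
\newcommand{\p}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lambda}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\del}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Isoperimetric regions in cosmological spacetimes]{Isoperimetric regions and constant mean curvature foliations in cosmological spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

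\begin{abstract}
We solve the isoperimetric problem, without any symmetry assumption, in spatially compact spacetimes of finite past volume which satisfy the timelike convergence condition. We also show that every cosmological spacetime is foliated by possibly noncompact hypersurfaces of constant mean curvature outside a closed union of null lines. This exceptional set has measure zero if the past or the future of each point has finite volume.
\end{abstract}

\maketitle

\section{Introduction}

On a closed Riemannian manifold $M^{n+1}$ with $\Rc\geq nK$, let $I(V)$ be the least boundary area of a domain of volume $V$. This function can rarely be computed, but its structure is well understood. Minimizers exist, their boundaries have constant mean curvature off a small singular set, and in the weak sense
\[II''+\tfrac 1n I'^{2}+nK\leq 0,\]
see \cite{BP,Bayle}. The L\'evy--Gromov inequality \cite[App.~C]{Gromov} is a consequence.

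In a spacetime the area has to be maximized instead. Sharp inequalities are known for cones in Minkowski space \cite{BE,LP}, on Lorentzian surfaces \cite{Bahn} and in warped products \cite{ACKW,LS}. In particular, Lambert and Scheuer \cite{LS} proved that the slices of a generalized Robertson-Walker space are isoperimetric under the null convergence condition. In the absence of symmetry, Cavalletti and Mondino \cite{CM} found a sharp inequality under timelike Ricci bounds. It involves the distance to a reference hypersurface as a third quantity and does not determine the maximizers at given volume.

The obstacle to a general theory is a loss of compactness. A smooth maximizer has constant mean curvature (CMC), and there are spatially compact spacetimes, even in vacuum, without any CMC Cauchy hypersurface \cite{BartnikCosmo,CIP}. The available existence theorems require barriers or further global assumptions \cite{BartnikCosmo,GL,Gerhardt83}. For the question of when CMC foliations exist and how much of the spacetime they cover, see \cite{DH,Rendall}. In this paper we show that both the isoperimetric problem and the foliation problem have a solution, once the hypersurfaces are allowed to be noncompact and to contain null lines.

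Let $(N^{n+1},\bar g)$, $n\geq 2$, be a connected, globally hyperbolic spacetime with compact Cauchy hypersurfaces, and let $K\in\bbR$. We call $N$ \emph{$K$-cosmological} if
\begin{equation}\label{Ric}
\ov{\Rc}(X,X)\geq nK\quad\text{for all unit timelike }X
\end{equation}
and if, in the case $K<0$ only, every compact set lies in the past of a smooth spacelike Cauchy hypersurface with mean curvature $H>n\sqrt{-K}$. Here $H>0$ means expansion. For $K=0$, \eqref{Ric} is the timelike convergence condition and we recover the cosmological spacetimes of \cite{BartnikCosmo}. The case $K<0$ allows for a positive cosmological constant.

For a Cauchy hypersurface $\Si$, which need not be smooth, we write $\abs{\Si}$ for its area and $\hat\Si=I^{-}(\Si)$. We say that $N$ has \emph{finite past volume} if $\vol(\hat\Si)<\infty$ for one, and hence every, $\Si$. Then the isoperimetric profile of $N$ is
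\[\p(V)=\sup\{\abs{\Si}\colon \vol(\hat\Si)=V\},\qquad 0<V<\vol(N).\]
Let $\cV$ be the interval $(0,\vol(N))$, from which we remove the maximum points of $\p$ if $K=0$. A \emph{past set} is an open set $E$ with $I^{-}(E)=E$.

\begin{thm}\label{main}
Let $N$ be $K$-cosmological with finite past volume. Then $\p$ is finite, positive and concave, and in the sense of measures
\begin{equation}\label{ODE}
\p\p''+\tfrac 1n\p'^{2}+nK\leq 0.
\end{equation}
Furthermore, for every $V\in\cV$:
\begin{enumerate}[(i)]
\item There is a unique past set $E_{V}$ of volume $V$ such that, for some $c_{V}>0$,
\begin{equation}\label{stab}
\abs{\Si}\leq\p(V)-c_{V}\vol(\hat\Si\setminus E_{V})^{2}
\end{equation}
for all Cauchy hypersurfaces with $\vol(\hat\Si)=V$. If $K\geq0$, then \eqref{stab} also holds with the constant $\p'(V)^{2}/(n\p(V))$, for either one-sided derivative.
\item Such a hypersurface satisfies $\abs{\Si}=\p(V)$ if and only if it is smooth, spacelike and of constant mean curvature.
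\end{enumerate}
\end{thm}

With $dr=dV/\p$ and $\vt=\p^{1/n}$, inequality \eqref{ODE} reads $\vt''+K\vt\leq0$. So $\p$ is the area--volume relation of the slices of a generalized Robertson-Walker space, whose warping factor obeys the curvature bound of $N$. In particular $\p^{(n+1)/n}$ is concave if $K\geq0$. Equality in \eqref{ODE} holds for the warped products over a closed hyperbolic manifold with $\vt=\sin r$, $r$ and $\sinh r$, where $K=1,0,-1$.

By \eqref{stab}, every maximizing sequence converges to $E_{V}$, which we call the \emph{isoperimetric region}. In general its boundary is not a Cauchy hypersurface, as one sees from the future of a Cauchy hypersurface in the examples of \cite{BartnikCosmo,CIP}. The second theorem describes these boundaries. Its first two parts need no assumption on the volume. A \emph{null line} is an inextendible achronal null geodesic, and the leaves of a foliation are understood to be smooth and to vary continuously.

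\begin{thm}\label{CMC}
Let $N$ be $K$-cosmological. Then there is a family $\cE$ of past sets, totally ordered by inclusion, whose boundaries cover $N$. The union $Z$ of the null lines contained in these boundaries is closed, and:
\begin{enumerate}[(i)]
\item Each $\del E\setminus Z$, $E\in\cE$, is empty or a smooth spacelike hypersurface of constant mean curvature, and the constant is non-increasing in $E$. The components of these hypersurfaces foliate $N\setminus Z$.
\item For almost every $p\in Z$, both $I^{+}(p)$ and $I^{-}(p)$ have infinite volume.
\item If $N$ has finite past volume, then $\vol(Z)=0$ and $E_{V}\in\cE$ for all $V\in\cV$. If $\p$ is differentiable at the points $V<W$ of $\cV$, then $H=\p'(V)$ on $\del E_{V}\setminus Z$ and
\begin{equation}\label{shear}
\int_{E_{W}\setminus E_{V}}\big(\abs{\mathring A}^{2}+\ov{\Rc}(\nu,\nu)-nK\big)\leq-\int_{V}^{W}\big(\p\p''+\tfrac1n\p'^{2}+nK\big).
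\end{equation}
Here $\nu$ and $\mathring A$ are the unit normal and the traceless second fundamental form of the leaves. Thus equality in \eqref{ODE} on $(V,W)$ forces the leaves in between to be totally umbilic.
\end{enumerate}
\end{thm}

In particular, a cosmological spacetime without null lines is entirely foliated by CMC hypersurfaces. We also obtain Lorentzian counterparts of the inequalities of L\'evy--Gromov and of Brendle \cite{Brendle}. They are equalities in the models above.

\begin{cor}\label{LG}
\begin{enumerate}[(i)]
\item If $N$ is $1$-cosmological, then $\vol(N)<\infty$ and
\[\frac{\p(V)}{\vol(N)}\geq\frac{\sin^{n}R}{\int_{0}^{\pi}\sin^{n}},\qquad\text{where}\quad\frac{V}{\vol(N)}=\frac{\int_{0}^{R}\sin^{n}}{\int_{0}^{\pi}\sin^{n}}.\]
\item Let $N$ be $0$-cosmological with finite past volume, let $d(\cS_{0},\cdot)$ be the time separation from a smooth spacelike Cauchy hypersurface and
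\[\theta=\limsup_{s\to\infty}s^{-n-1}\vol\{d(\cS_{0},\cdot)<s\}.\]
Then $\p(V)\geq(n+1)\theta^{\frac{1}{n+1}}V^{\frac{n}{n+1}}$ for all $V$.
\end{enumerate}
\end{cor}

The results have limits. Theorem \ref{main} does not contain the theorem of \cite{LS}, which also covers spaces such as the full de Sitter space. We make no uniqueness claim for the members of $\cE$ other than the $E_{V}$, and we do not decide whether $Z$ can be nonempty when the past volume is finite.

If a foliation by compact CMC hypersurfaces is given, then \eqref{ODE} follows from the lapse equation. This is the mechanism behind the monotonicity formulae of Fischer--Moncrief \cite{FM} and Anderson \cite{Anderson}, see also \cite{Reiris}. We make it available in general by prescribing $H=\la+\psi_{j}$. The functions $\psi_{j}$ tend to zero locally and create barriers far out, and they are steep enough not to spoil the sign in the lapse equation. The regularity of the limit rests on Bartnik's interior estimate \cite{BartnikReg}, and the size of $Z$ is controlled by the flux of the normal field.

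\section{Conventions and some hypersurface geometry}

\subsection*{Basic notation}
By \cite{BS} we may write
\[N=\bbR\times\cS_{0},\qquad\bar g=-\beta^{2}dt^{2}+g_{t},\]
where $t$ takes all real values along each inextendible causal curve. The Cauchy hypersurfaces are exactly the achronal graphs $\{t=\rho\}$ over $\cS_{0}$. Here $\rho$ is Lipschitz and $\hat\Si=\{t<\rho\}$. The induced metric exists almost everywhere, is positive semidefinite and defines the area. We write $d$ for the time separation and identify $\cS_{0}$ with $\{t=0\}$.

A smooth spacelike hypersurface has future unit normal $\nu$, second fundamental form $A=(h_{ij})$ with $h_{ij}=\bar g(\ov\n_{i}\nu,x_{j})$, and \emph{tilt}
\[v=-\bar g(\nu,\beta^{-1}\del_{t})\geq1.\]
Under a variation with velocity $\ell\nu$ the area element changes at the rate $\ell H$, and
\begin{equation}\label{varH}
\dot H=\Delta\ell-\big(\abs{A}^{2}+\ov{\Rc}(\nu,\nu)\big)\ell.
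\end{equation}

\subsection*{Past sets}
The boundary of a past set is achronal and locally a Lipschitz graph \cite[Ch.~14]{ONeill}, with locally uniform Lipschitz constants. We equip the space of past sets, including $\emptyset$ and $N$, with the $L^{1}_{\mathrm{loc}}$-topology of the characteristic functions. It is metrizable and compact.

Indeed, by compactness in $BV_{\mathrm{loc}}$, any sequence $E_{j}$ subconverges to a measurable set $F$. Consider the past set $E=\{p\colon\vol(I^{+}(p)\cap F)>0\}$. Every $p\in E$ lies in $E_{j}$ for large $j$. If $p\notin\ov E$, pick $p'\ll p$ outside $E$. Then $\vol(I^{+}(p')\cap I^{-}(p)\cap E_{j})\to0$, so $p\notin\ov{E_{j}}$ for large $j$. Hence $F=E$ almost everywhere. The argument also shows that $\del E_{j}\to\del E$ locally uniformly as graphs.

\subsection*{Area and volume calculations}
Let $\Si$ be a smooth spacelike Cauchy hypersurface with normal geodesics $\gamma_{x}(s)=\exp_{x}(s\nu)$. Every point of $N$ is joined to $\Si$ by a maximizing normal geodesic. Let $c_{-}(x)<0<c_{+}(x)$ be the parameters at which $\gamma_{x}$ ceases to exist or to maximize. The normal exponential map is a diffeomorphism from $\{c_{-}<s<c_{+}\}$ onto a set of full measure, see \cite{TG}. Its Jacobian $J(s,x)$ satisfies $\del_{s}J=H_{\Si}J$, where $H_{\Si}$ is the mean curvature of the parallel hypersurfaces, and
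\begin{equation}\label{Ray}
\del_{s}H_{\Si}\leq-\tfrac1nH_{\Si}^{2}-nK.
\end{equation}
In particular, $H_{\Si}$ is bounded above on $I^{+}(\Si)$ and bounded below on $I^{-}(\Si)$. The next two lemmata are comparison results of Heintze--Karcher type, compare \cite{CM,TG}.

\begin{lemma}\label{area}
For $\Si$ as above and every Cauchy hypersurface $\Si'$,
\[\abs{\Si'}-\abs{\Si}\leq\int_{N}(\chi_{\hat\Si'}-\chi_{\hat\Si})H_{\Si}.\]
Consequently $\p$ is finite if $N$ has finite past volume.
\end{lemma}

\begin{proof}
Each $\gamma_{x}$ meets $\Si'$ at exactly one parameter $s(x)$, which is continuous in $x$. The normal exponential map pulls $\bar g$ back to $-ds^{2}+g_{s}$ with $g_{s}\geq0$. As $\Si'$ is achronal, $s(\cdot)$ is therefore Lipschitz, and the map $x\mapsto\gamma_{x}(s(x))$ has area Jacobian at most $\abs{J(s(x),x)}$. It sends $\{c_{-}\leq s\leq c_{+}\}$ onto $\Si'$. If $\bar s$ is the truncation of $s$ to $[c_{-},c_{+}]$, the area formula gives
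\[\abs{\Si'}\leq\int_{\Si}J(\bar s(x),x)=\abs{\Si}+\int_{\Si}\int_{0}^{\bar s(x)}H_{\Si}J\,ds,\]
which is the claim. The one-sided bounds on $H_{\Si}$ then yield
\[\abs{\Si'}\leq\abs{\Si}+c\big(\vol(\hat\Si')+\vol(\hat\Si)\big).\qedhere\]
\end{proof}

\begin{lemma}\label{cone}
Let $D$ be a Borel subset of a smooth spacelike Cauchy hypersurface with $d(\cdot,p)\geq\delta>0$ on $D$. Then $\abs{D}\leq c(n,K,\delta)\vol(I^{-}(p))$.
\end{lemma}

\begin{proof}
We use polar coordinates $(s,\xi)$ on $I^{-}(p)$, with Jacobian $J$. Let $G$ be the set of past unit vectors $\xi$ whose geodesic meets $D$, at $s(\xi)\geq\delta$, and maximizes up to there. As before, $\abs{D}\leq\int_{G}J(s(\xi),\xi)$. The Riccati inequality gives $\del_{s}J\leq cJ$ for $\delta/2\leq s\leq s(\xi)$. Hence $J(s(\xi),\xi)\leq c\int_{0}^{s(\xi)}J\,ds$, and we integrate over $G$.
\end{proof}

\section{Approximating foliations}

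We use the following theorem of Gerhardt \cite{Gerhardt83,Gerhardt00}, stated with our sign convention. Let $f\in C^{\infty}(N)$ and let $M_{-}\subset I^{-}(M_{+})$ be smooth spacelike Cauchy hypersurfaces with $H\geq f$ on $M_{-}$ and $H\leq f$ on $M_{+}$. Then between these barriers there is a smooth spacelike graph over $\cS_{0}$ with $H=f$.

Put $\Lambda=\bbR$ if $K\geq0$ and $\Lambda=(n\sqrt{-K},\infty)$ if $K<0$. Then
\[q(\la):=\tfrac1n\la^{2}+nK\geq0\quad\text{on }\Lambda.\]
For $j\in\mathbb N$ define
\[N_{j}=\{\abs{t}\leq j+1\},\qquad\Lambda_{j}=\Lambda\cap(-j,j),\qquad\psi_{j}=\frac{\sinh(m_{j}t)}{\sinh(m_{j}j)}.\]
Every future unit vector $X$ satisfies $d\psi_{j}(X)>m_{j}\beta^{-1}\abs{\psi_{j}}$. We choose $m_{j}\geq j$ so large that $m_{j}\beta^{-1}\geq 2j/n$ on $N_{j}$ and $\abs{\psi_{j}}>j+\abs{H}$ on the two slices forming $\del N_{j}$. Then $\psi_{j}\to0$ in $C^{\infty}_{\mathrm{loc}}(N)$. Moreover, on $N_{j}$,
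\begin{equation}\label{key}
d\psi_{j}(X)+\tfrac1n(\la+\psi_{j})^{2}>\tfrac1n\la^{2}
\end{equation}
for all $\la\in\Lambda_{j}$ and all future unit vectors $X$.

\begin{lemma}\label{exist}
For $\la\in\Lambda_{j}$ there is exactly one smooth spacelike Cauchy hypersurface $\Si_{j,\la}\subset N_{j}$ with $H=\la+\psi_{j}$. It avoids $\del N_{j}$, and it maximizes
\[\abs{\Si}-\int_{N}(\chi_{\hat\Si}-\chi_{\hat\cS_{0}})(\la+\psi_{j})\]
among all Cauchy hypersurfaces in $N_{j}$.
\end{lemma}

\begin{proof}
Let $f=\la+\psi_{j}$. The components of $\del N_{j}$ are strict barriers, so a solution $\Si$ exists and no solution touches them. Along the normal geodesics of $\Si$ within $N_{j}$, the function $y=H_{\Si}-f$ vanishes at $s=0$. By \eqref{Ray} and \eqref{key},
\[\del_{s}y<-\tfrac1n(H_{\Si}+f)y-q(\la).\]
Hence $y<0$ for $s>0$ and $y>0$ for $s<0$. By Lemma \ref{area}, every other Cauchy hypersurface in $N_{j}$ gives the functional a strictly smaller value. This also proves uniqueness.
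\end{proof}

\begin{lemma}\label{lapse}
The hypersurfaces $\Si_{j,\la}$, $\la\in\Lambda_{j}$, smoothly foliate an open set. As $\la$ decreases, they move to the future with a normal speed $\ell>0$ satisfying
\begin{equation}\label{intlapse}
\int_{\Si_{j,\la}}\big(\abs{\mathring A}^{2}+\ov{\Rc}(\nu,\nu)-nK+q(\la)\big)\ell\leq\abs{\Si_{j,\la}}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{varH}, the linearization of $H-\psi_{j}$ is $\Delta-Q$, where
\[Q=\abs{A}^{2}+\ov{\Rc}(\nu,\nu)+d\psi_{j}(\nu)>\abs{\mathring A}^{2}+\ov{\Rc}(\nu,\nu)-nK+q(\la)\geq0\]
due to \eqref{key}. This operator is invertible. The implicit function theorem and uniqueness give smooth dependence on $\la$, with
\[-\Delta\ell+Q\ell=1.\]
At a minimum of $\ell$ we have $Q\ell\geq1$, so $\ell>0$. Integrating the equation yields \eqref{intlapse}.
\end{proof}

\begin{lemma}\label{cover}
For every $T>0$ there are $\la_{-}<\la_{+}$ in $\Lambda$ such that, for large $j$,
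\[\Si_{j,\la_{+}}\subset\{t<-T\},\qquad\Si_{j,\la_{-}}\subset\{t>T\}.\]
\end{lemma}

\begin{proof}
There is $\delta>0$ such that every $p$ with $t(p)\geq-T$ satisfies $d(p',p)\geq\delta$ for some $p'$ with $t(p')=-T-1$. Suppose that $\Si_{j,\la_{+}}$ contains such a point $p$. Then the maximizing normal geodesic from $p'$ to $\Si_{j,\la_{+}}$ has length at least $\delta$. At its foot point $t\geq-T-1$, so there $H\geq\la_{+}-1$ for large $j$. If $\la_{+}$ is large in terms of $n,K,\delta$, then \eqref{Ray} produces a focal point to the past within distance less than $\delta$, a contradiction.

If $K\geq0$, the time reversed argument provides $\la_{-}$. If $K<0$, there are a smooth spacelike Cauchy hypersurface $M\subset\{t>T\}$ and $\la_{-}\in\Lambda$ with $H>\la_{-}$ on $M$. For large $j$, $M$ is a past barrier for $\la_{-}+\psi_{j}$. By uniqueness, $\Si_{j,\la_{-}}\subset J^{+}(M)$.
\end{proof}

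Thus the unit normal field $\nu_{j}$ and the tilt $v_{j}$ of the $j$-th foliation are defined on any given compact set, once $j$ is large.

\section{Gradient estimates}

The first two lemmata are due to Bartnik \cite{BartnikReg}, and to Bartnik and Simon \cite{BSi} in Minkowski space. We include proofs, because we need them for varying ambient metrics.

\begin{lemma}\label{interior}
Let $\tau$ be smooth and increasing to the future near a compact set $B$, with $\tau\geq0$ and $-2\leq\bar g(\ov\n\tau,\ov\n\tau)\leq-\frac12$ on $B$. Let $\Si$ be spacelike with $H=f_{|\Si}$. Suppose that $\Si\cap B$ is compact and that $\tau=0$ on $\Si\cap\del B$. Then $u=d\tau(\nu)$ satisfies
\[u\tau^{m}\leq2\max_{B}\tau^{m}\quad\text{on }\Si\cap B,\]
where $m$ depends only on $n$ and on $C^{3}$-bounds for $\bar g,\bar g^{-1},\tau$ and $f$ on $B$.
\end{lemma}

\begin{proof}
Let $(e_{i})$ be an orthonormal frame of $\Si$. In a fixed Riemannian metric, $\nu$ and the $e_{i}$ have length at most $cu$. We have
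\[\n_{ij}\tau=uh_{ij}+\ov\n^{2}\tau(e_{i},e_{j}),\qquad\n_{i}u=h_{i}^{j}\n_{j}\tau+\ov\n^{2}\tau(e_{i},\nu).\]
Differentiating once more and using the Codazzi equation, we get
\[\abs{\Delta\tau}\leq cu^{2},\qquad\Delta u\geq u\abs{A}^{2}-c\abs{A}u^{2}-cu^{3}.\]
Suppose that $u\tau^{m}$ has a positive maximum at a point where $u\geq2$. There $u^{2}/2\leq\abs{\n\tau}^{2}\leq u^{2}$ and $\n u=-\alpha u\n\tau$ with $\alpha=m/\tau$. Choosing $e_{1}$ parallel to $\n\tau$, we find $\abs{h_{11}}\geq(\alpha-c)u$. Since $h_{11}=H-\sum_{i\geq2}h_{ii}$, we also have $\abs{A}^{2}\geq(1+\frac1n)h_{11}^{2}-H^{2}$. For $\alpha\geq c$ it follows that
\begin{align*}
0\geq\Delta\log(u\tau^{m})&\geq\abs{A}^{2}-c\abs{A}u-cu^{2}-\big(1+\tfrac1m\big)\alpha^{2}u^{2}-c\alpha u^{2}\\
&\geq\Big(\big(1+\tfrac1{2n}\big)(\alpha-c)^{2}-\big(1+\tfrac1m\big)\alpha^{2}-c\alpha-c\Big)u^{2}.
\end{align*}
As $\alpha\geq m/\max_{B}\tau$, this is impossible for large $m$.
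\end{proof}

\begin{lemma}\label{dichotomy}
Let $E$ be a past set in $N$ or in Minkowski space. Suppose that $\bar g_{j}\to\bar g$ and $f_{j}\to\la\in\bbR$ locally smoothly. Let $\Si_{j}$ be $\bar g_{j}$-spacelike graphs with $H=f_{j}$ which converge locally uniformly to $\del E$. Then for each $p\in\del E$ exactly one of the following holds.
\begin{enumerate}[(i)]
\item Near $p$, $\del E$ is smooth and spacelike with $H=\la$, and the convergence is smooth. We then call $p$ a \emph{regular} point of $\del E$.
\item The point $p$ lies on a null line contained in $\del E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $\del E$ contains no future directed null segment starting at $p$. A causal curve between two points of $\del E$ stays in $\del E$, and it is a null geodesic by achronality. Hence $J^{+}(p)\cap\del E=\{p\}$. Choose $t_{1}$ slightly larger than $t(p)$ and then $p'\ll p$ close to $p$. We can arrange that $J^{+}(p')\cap\{t\leq t_{1}\}$ lies in a convex normal neighbourhood and that $J^{+}(p')\cap\{t=t_{1}\}$ misses $\del E$. Put
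\[\tau=d(p',\cdot)-\tfrac12d(p',p),\qquad B=\{\tau\geq0,\ t\leq t_{1}\}.\]
For large $j$, Lemma \ref{interior} applies to $\Si_{j}$ and $\bar g_{j}$ with a fixed $m$. So the graphs are uniformly spacelike near $p$, and their equations are uniformly elliptic. The De Giorgi--Nash and Schauder estimates give (i). The same conclusion holds if there is no past directed null segment.

Hence at a point which is not regular, $\del E$ contains null segments in both time directions. By achronality they join without a corner. Their endpoints are not regular either, so the geodesic remains in the closed set $\del E$ as long as it exists.
\end{proof}

The next lemma shows that the tilt at a single point decides between the two cases.

\begin{lemma}\label{point}
Let the leaves $\Si_{j,\la_{j}}$ pass through $p$, and suppose that along a subsequence $\hat\Si_{j,\la_{j}}\to E$, $\la_{j}\to\la$ and $v_{j}(p)\leq\Gamma$. Then $p$ is a regular point of $\del E$.
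\end{lemma}

\begin{proof}
View the leaves as graphs over $\cS_{0}$. Let $r_{j}$ be the distance from the projection of $p$ to the set over which the tilt is at least $2\Gamma$. If $r_{j}$ does not tend to zero, then $\del E$ is uniformly spacelike near $p$, and Lemma \ref{dichotomy} gives the claim.

Otherwise we dilate the coordinates around $p$ by $r_{j}^{-1}$ and the metric by $r_{j}^{-2}$. A subsequence converges to an entire achronal graph in Minkowski space, which is uniformly spacelike near the origin. An entire achronal graph containing a null line is a null hyperplane, because the future and the past of the line are the two open half-spaces bounded by that hyperplane. So there is no null line. By Lemma \ref{dichotomy}, the convergence is smooth and the limit is an entire spacelike graph with $H=0$. By the theorem of Cheng and Yau \cite{CY}, such a graph is a hyperplane. But its tilt is at most $\Gamma$ at the origin and equals $2\Gamma$ at some other point, a contradiction.
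\end{proof}

\begin{lemma}[Integral gradient bound]\label{flux}
Let $B\subset I^{-}(p)$ be compact and $\vol(I^{-}(p))<\infty$. Then
\[\limsup_{j\to\infty}\int_{B}v_{j}<\infty.\]
The same holds with $I^{+}(p)$ in place of $I^{-}(p)$.
\end{lemma}

\begin{proof}
Choose $T$ with $B\subset\{\abs{t}\leq T\}$, and $\la_{\pm}$ as in Lemma \ref{cover}. Let $\delta=\min_{B}d(\cdot,p)>0$ and $D=B\cap\{t=s\}$. We move $D$ along $-\nu_{j}$ until it reaches a set $D'\subset\Si_{j,\la_{+}}$. The region $\Omega$ swept out lies in $I^{-}(p)$, and $d(\cdot,p)\geq\delta$ on $D'$. The divergence of $\nu_{j}$ is the mean curvature of the leaves, which is at most $\la_{+}+1$ in $\Omega$ for large $j$. Integration along the flow lines and Lemma \ref{cone} give
\[\int_{D}v_{j}=\abs{D'}+\int_{\Omega}\ov{\operatorname{div}}\,\nu_{j}\leq\big(c(n,K,\delta)+\abs{\la_{+}}+1\big)\vol(I^{-}(p)).\]
Now integrate over $s\in[-T,T]$. In the time reversed case we flow to $\Si_{j,\la_{-}}$ and use $\ov{\operatorname{div}}\,\nu_{j}\geq\la_{-}-1$.
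\end{proof}

\section{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{main}]
The profile is finite by Lemma \ref{area}. It is positive, since every volume is enclosed by a $t$-slice.

\emph{Step 1: The differential inequality.} By Lemma \ref{lapse} we may parametrize the $j$-th foliation by the enclosed volume. Denote the leaves by $\Si_{j}(V)$, their parameters by $\la_{j}(V)$ and their areas by $a_{j}(V)$. By Lemma \ref{cover}, on a compact subinterval of $(0,\vol(N))$ these are defined for large $j$, and $\la_{j}$ stays in a compact subset of $\Lambda$. Put
\[P_{j}(\Si)=\int_{N}(\chi_{\hat\Si}-\chi_{\hat\cS_{0}})\psi_{j},\qquad\p_{j}(V)=a_{j}(V)-P_{j}(\Si_{j}(V)).\]
Since $\psi_{j}$ has the sign of $t$, we have $P_{j}\geq0$. Moreover $P_{j}(\Si)\to0$ for each fixed $\Si$. If $\vol(\hat\Si)=V$ and $j$ is large, Lemma \ref{exist} gives
\[\abs{\Si}-P_{j}(\Si)\leq\p_{j}(V)\leq a_{j}(V)\leq\p(V).\]
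Hence both $\p_{j}$ and $a_{j}$ converge pointwise to $\p$. The first variation formula and \eqref{intlapse} yield
\[\p_{j}'=\la_{j},\qquad\p_{j}''=-\Big(\int_{\Si_{j}(V)}\ell\Big)^{-1}\leq-\frac{q(\la_{j})}{a_{j}}\leq0.\]
So $\p$ is concave, and the convergence of $\p_{j}$, and therefore of $a_{j}$, is locally uniform. Also $\la_{j}\to\p'$ wherever $\p$ is differentiable. Passing to the limit in distributions gives $\p''\leq-q(\p')/\p$, which is \eqref{ODE}.

\emph{Step 2: The isoperimetric regions.} Let $V\in\cV$. Near $V$, the function $q(\p')$ is bounded below by a positive constant. For $K>0$ this is clear, for $K=0$ it follows from concavity, and for $K<0$ from the bounds on $\la_{j}$. Hence
\[\omega(\delta)=2\p(V)-\p(V+\delta)-\p(V-\delta)\]
is at least $c\delta^{2}$ for small $\delta$. As $\omega$ is non-decreasing and only defined for $\delta<V$, we get $\omega(\delta)\geq c_{V}\delta^{2}$ on its whole domain.

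Let $\Si$ and $\Si'$ both enclose the volume $V$, and let $\delta=\vol(\hat\Si\setminus\hat\Si')$. The maximum and the minimum of their graph functions define Cauchy hypersurfaces which enclose $V+\delta$ and $V-\delta$. The sum of the areas is unchanged, because the differentials of two Lipschitz functions agree almost everywhere on their coincidence set. Thus
\begin{equation}\label{lattice}
\abs{\Si}+\abs{\Si'}\leq2\p(V)-\omega(\delta).
\end{equation}
It follows that $\hat\Si_{j}(V)$ is a Cauchy sequence in $L^{1}(N)$. Its limit is a past set $E_{V}$ of volume $V$. We put $\Si'=\Si_{j}(V)$ in \eqref{lattice} and let $j\to\infty$ to obtain \eqref{stab}. Since \eqref{stab} forces every maximizing sequence to converge to $E_{V}$, this set is unique.

If $K\geq0$, put $a=\frac{n}{n+1}$ and $x=\delta\p'(V)/(a\p(V))$. By \eqref{ODE}, $\p^{1/a}$ is concave. Hence $\abs{x}<1$ and $\p(V\pm\delta)\leq\p(V)(1\pm x)^{a}$. The binomial series shows $(1+x)^{a}+(1-x)^{a}\leq2-a(1-a)x^{2}$, so
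\[\omega(\delta)\geq\frac{\p'(V)^{2}}{n\p(V)}\,\delta^{2}.\]

\emph{Step 3: Equality.} If $\abs{\Si}=\p(V)$, then $\Si=\del E_{V}$ by \eqref{stab}. This set is compact and so contains no null line. By Lemma \ref{dichotomy}, applied to a subsequence of $\Si_{j}(V)$, it is smooth, spacelike and of constant mean curvature.

Conversely, let $\Si$ be smooth and spacelike with $H=\la$. We claim that $\la\in\Lambda$. Otherwise $K<0$ and $\la\leq\la_{0}:=n\sqrt{-K}$. Choose a smooth spacelike Cauchy hypersurface $M\subset I^{+}(\Si)$ with $H>\la_{0}$. By \eqref{Ray}, we have $H_{\Si}\leq\la_{0}<H_{M}$ between the two hypersurfaces. Applying Lemma \ref{area} in both directions gives
\[\abs{M}-\abs{\Si}\leq\la_{0}\vol(\hat M\setminus\hat\Si)<\abs{M}-\abs{\Si},\]
which is absurd. So $q(\la)\geq0$, and \eqref{Ray} gives $H_{\Si}\leq\la$ on $I^{+}(\Si)$ and $H_{\Si}\geq\la$ on $I^{-}(\Si)$. By Lemma \ref{area}, $\abs{\Si}=\p(V)$.
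\end{proof}

\begin{proof}[Proof of Theorem \ref{CMC}]
The space of past sets is compact and metrizable. We may thus pass to a subsequence along which the closures of the families $\{\hat\Si_{j,\la}\colon\la\in\Lambda_{j}\}$ converge in the Hausdorff sense to a compact family $\cE$. It inherits the total order. By Lemma \ref{cover}, every $p\in N$ lies on a leaf of the $j$-th foliation for large $j$, and the parameters of all leaves meeting a fixed compact set are bounded. Hence the boundaries $\del E$, $E\in\cE$, cover $N$, and Lemma \ref{dichotomy} applies to each of them. The set $Z$ is closed, by the compactness of $\cE$ and the continuous dependence of geodesics on their initial data.

(i) Points of $\del E\setminus Z$ are regular. If $\hat\Si_{j,\la_{j}}\to E$, the mean curvature at all these points is $\lim\la_{j}$. It is non-increasing in $E$ by Lemma \ref{lapse}. Suppose that $E\subset E'$ have a common boundary point outside $Z$. The upper graph has mean curvature at most that of the lower one, so the two coincide locally by the strong maximum principle. Hence the components of the sets $\del E\setminus Z$ partition $N\setminus Z$.

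Let $p\notin Z$ and $p_{j}\to p$. Every subsequential limit of the approximating leaves through $p_{j}$ is one of the boundaries through $p$, and these agree near $p$. By Lemma \ref{dichotomy}, the convergence is smooth there. In particular the $v_{j}$ are uniformly bounded near $p$ for large $j$. So all limit leaves passing close to $p$ are graphs over a fixed ball with uniform estimates of every order. As they are disjoint, they depend continuously on their height over the centre of the ball, and thus they form a foliation.

(ii) Let $p$ lie on a null line $\gamma\subset\del E$ with $E\in\cE$. Then $p$ is not a regular point of $\del E'$ for any $E'\in\cE$. Otherwise $\gamma$ would cross $\del E'$ transversally and meet both $E'$ and $N\setminus\ov{E'}$, which excludes both $E'\subset E$ and $E\subset E'$. By Lemma \ref{point},
\[v_{j}(p)\to\infty\qquad\text{for all }p\in Z.\]
Lemma \ref{flux} and Fatou's lemma give $\vol(Z\cap I^{-}(p'))=0$ for every $p'$ in
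\[G=\{p'\colon\vol(I^{-}(p'))<\infty\}.\]
Hence $\vol(Z\cap I^{-}(G))=0$. The remaining points of $G$ lie in $\del I^{-}(G)$, which has measure zero. The same argument applies to the points whose future has finite volume.

(iii) Now every point has a past of finite volume, so $\vol(Z)=0$. By construction $E_{V}=\lim\hat\Si_{j}(V)\in\cE$, and its mean curvature is $\lim\la_{j}(V)=\p'(V)$. We integrate \eqref{intlapse} with respect to $\la$ and use the coarea formula:
\[\int_{\hat\Si_{j}(W)\setminus\hat\Si_{j}(V)}\big(\abs{\mathring A}^{2}+\ov{\Rc}(\nu_{j},\nu_{j})-nK\big)\leq-\int_{V}^{W}\big(a_{j}\p_{j}''+q(\la_{j})\big).\]
The integrand on the left is nonnegative, and it converges at each point of $N\setminus Z$ by the proof of (i). On the right, $a_{j}\to\p$ uniformly, $\la_{j}\to\p'$ boundedly almost everywhere, and $\p_{j}''\to\p''$ weakly as measures, with no atoms of $\p''$ at $V$ or $W$. Fatou's lemma gives \eqref{shear}.
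\end{proof}

\begin{proof}[Proof of Corollary \ref{LG}]
(i) By \eqref{Ray} with $K=1$, the normal geodesics of $\cS_{0}$ have $\abs{c_{\pm}}\leq\pi$ and bounded Jacobian. So $\vol(N)<\infty$. We now follow Gromov's argument \cite[App.~C]{Gromov}. Let $r_{0}$ correspond to $V$ under $dr=dV/\p$, and define $s\in(0,\pi)$ by $\vt'(r_{0}+)=\vt(r_{0})\cot s$. From $\vt''+\vt\leq0$ and $\vt>0$ we infer that, on the domain of $\vt$,
\[0<s+r-r_{0}<\pi,\qquad\vt(r)\leq\vt(r_{0})\frac{\sin(s+r-r_{0})}{\sin s}.\]
Integrating $dV=\vt^{n}dr$, we obtain
\[\frac{V}{\p(V)}\leq\frac{\int_{0}^{s}\sin^{n}}{\sin^{n}s},\qquad\frac{\vol(N)-V}{\p(V)}\leq\frac{\int_{s}^{\pi}\sin^{n}}{\sin^{n}s}.\]
The first bound increases in $s$ and the second decreases. We use the first if $s\leq R$ and the second otherwise.

(ii) We may assume $\theta>0$, so that $\vol(N)=\infty$. Let $w(s)=\vol\{d(\cS_{0},\cdot)<s\}$. In normal coordinates over $\cS_{0}$ we see that $w$ is finite and locally Lipschitz, and that for almost every $s$ the derivative $w'(s)$ is the area of $\{\gamma_{x}(s)\colon c_{+}(x)>s\}$. For large $j$, the part of this set in $\{t<j\}$ lies in the Cauchy hypersurface which bounds $\{d(\cS_{0},\cdot)<s\}\cap\{t<j\}$. Letting $j\to\infty$ gives $w'\leq\p(w)$.

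Since $\p^{(n+1)/n}$ is positive and concave, $\p(w)\leq\p(V)(w/V)^{n/(n+1)}$ for $w\geq V$. Hence, for almost all large $s$,
\[(n+1)\big(w^{\frac1{n+1}}\big)'\leq\p(V)V^{-\frac n{n+1}},\]
and the claim follows by integration.
\end{proof}

\end{document}
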